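\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\K{\mathbb K}
\def\cC{\mathcal C}
\def\eps{\varepsilon}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}

\title{A linear bound for the number of zeros of pseudo-Abelian integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a planar polynomial vector field with a Darboux first integral $\prod|P_i|^{a_i}$, the exponents being arbitrary real numbers. The limit cycles born from a period annulus under a perturbation of degree $n$ are governed, at first order, by a pseudo-Abelian integral. We prove that this integral either vanishes identically or has at most $Cn$ zeros, where $C$ depends only on the unperturbed system. This order of growth is optimal. The bound holds on the whole annulus, however degenerate its boundary graphics are, and needs no genericity or Diophantine hypothesis. Linear bounds were known for Abelian integrals, whose monodromy has finite rank. This fails for irrational exponents, and we use instead a rank theorem for the singularities of the integrals, proved by means of the Laplace transform.
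\end{abstract}

\section{Introduction}

This paper concerns the quantitative side of Hilbert's 16th problem near systems with a center. Such systems require a special treatment in the program of Dumortier, Roussarie and Rousseau \cite{DRR} for quadratic vector fields. For instance, Roussarie and Rousseau \cite{RR} study the graphics surrounding the center of
\begin{equation}\label{RRsys}
\dot x=-y+Bx^2,\qquad \dot y=x+xy,
\end{equation}
and the case $B=0$ is treated in \cite{Lu}. These works establish finiteness. The recent preprint \cite{O} asserts a finite bound for the number of limit cycles in each degree, but gives no estimate of it. There remains the question of \emph{how many} limit cycles can appear. For perturbations of integrable systems this is Arnold's infinitesimal problem \cite[Problem 1989-17]{A}.

For polynomial Hamiltonians, the first order of the problem is the count of zeros of Abelian integrals. An explicit bound is known \cite{BNY}. The number of zeros grows linearly with the degree of the perturbation, by a theorem of Petrov and Khovanskii (see \cite{Z}, and \cite{HI,BD} for explicit versions). But most quadratic centers have no algebraic first integral. For $B\neq0,\frac12$, a first integral of \eqref{RRsys} is
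$(1+y)^{-2B}\left(y-\frac{2B-1}{2}x^2+\frac1{2B}\right)$. It is of \emph{Darboux type}:
\begin{equation}\label{H}
H=|P_1|^{a_1}\cdots|P_k|^{a_k},\qquad P_i\in\R[x,y],\quad a_i\in\R .
\end{equation}
The integrals of rational forms along the ovals of such a function are called \emph{pseudo-Abelian}. When the exponents are incommensurable, the complex level curves are not algebraic, and the methods based on a Picard--Fuchs equation do not apply. Bobie\'nski and Marde\v si\'c \cite{BM} and Novikov \cite{N} proved that, under genericity assumptions and for forms of fixed degree, the number of zeros is locally uniformly bounded. Some degenerate cases followed, see \cite{BMN}. These proofs give no rate. As far as we know, no estimate in terms of the degree was available for a general $H$, even a fixed one. We obtain the optimal order.

The proof has four ingredients.
\begin{itemize}
\item We regard the integrals as a module over $\C[\theta]$, where $\theta=d/dt$ and $t=\log H$. A reduction of poles in the twisted de Rham complex (compare \cite{D}) brings us to combinations of $O(n)$ derivatives of finitely many fixed functions.
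\item We continue these functions in the complex domain. They may have infinitely many independent branches, but each branch satisfies a difference equation at infinity. This last fact was found in \cite{BM,N} near generic polycycles.
\item We show that functions of this kind which are independent over $\C[\theta]$ have formally independent singular parts. This is the main new step. It gives a lower bound for \emph{every} combination of their derivatives. The study of singularities through Laplace integrals is borrowed from resurgence theory \cite{E,Ph}; see \cite{KS} for closed $1$-forms.
\item We count the zeros by Jensen's formula on compact intervals, and by Petrov's argument \cite{P}, in the form used in \cite{BM,N}, near the boundary graphics.
\end{itemize}

Let $\Pi=P_1\cdots P_k$. Some of the exponents $a_i$ may vanish. A \emph{family of ovals} is a continuous family of closed curves $\gamma(t)\subset\{\Pi\neq0,\ \log H=t\}$ on which $dH\neq0$. Here $t$ runs over an open interval $I$, possibly unbounded. A \emph{form of degree at most $n$} is a form
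$$\omega=\Pi^{-l}(A_1\,dx+A_2\,dy),\qquad A_i\in\R[x,y],\quad \deg A_i\leq n,\quad 0\leq l\leq n.$$
The \emph{order} of a function at an end of $I$ is the supremum of the numbers $\lambda$ such that it is $O(|t-c|^\lambda)$, for a finite end $c$, or $O(e^{-\lambda|t|})$, for an infinite end.

\begin{theorem}\label{main1}
For every $H$ of the form \eqref{H} and every family of ovals, there is a constant $C$ with the following property. Let $\omega$ be a form of degree at most $n$, $n\geq1$, such that $f(t)=\oint_{\gamma(t)}\omega$ is not identically zero. Then $f$ has at most $Cn$ zeros in $I$, counted with multiplicity, and its order at each end of $I$ is at most $Cn$.
\end{theorem}

\begin{theorem}\label{main2}
Let $X_0$ be a polynomial vector field with a nonconstant first integral \eqref{H}, and let $\mathcal A$ be a period annulus of $X_0$. There is a constant $C$ with the following property. Let $Y$ be a polynomial vector field of degree at most $n$, $n\geq1$, whose Melnikov function on $\mathcal A$ is not identically zero. Then this function has at most $Cn$ zeros, counted with multiplicity. Hence, for every compact $K\subset\mathcal A$ and all sufficiently small $\eps\neq0$, the field $X_0+\eps Y$ has at most $Cn$ limit cycles in $K$.
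\end{theorem}

These results have the following limits. The constant $C$ depends on the unperturbed system, and we do not compute it. We do not count cycles detected only by Melnikov functions of higher order, nor cycles which tend to the boundary graphic. Exponential factors and non-real exponents are not covered. In particular, the results give no bound for the number of limit cycles of all quadratic systems. The preprint \cite{O} is not used.

Section 2 states three auxiliary theorems, from which Theorems \ref{main1} and \ref{main2} are deduced in Section 3. The analytic continuation is carried out in Appendix I, the rank theorem and the growth estimate are proved in Appendix II, and the zeros are counted in Appendix III.

\section{Preliminaries}

\begin{notation}
The letter $C$ denotes constants independent of $n\geq1$ and of the form or function being estimated. We write $Z(u,I)$ for the number of zeros of $u$ in $I$, with multiplicity, and set $Z(0,I)=0$. We put $\theta=d/dt$ and $(T_\alpha u)(t)=u(t+2\pi i\alpha)$. A \emph{variation operator} is a finite product of operators $T_\alpha-1$ with $\alpha>0$.
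\end{notation}

A holomorphic function killed by a variation operator has polynomial growth on closed vertical strips in its domain. This follows by induction on the number of factors.

\subsection{Blow-up of the polar locus}

Let $U=\C^2\setminus\{\Pi=0\}$ and $\eta=\sum a_i\,dP_i/P_i$. Blowing up points of $\C P^2$ outside $U$, we get a smooth projective surface $S\supset U$ such that $D=S\setminus U=\bigcup D_j$ has simple normal crossings. The form $\eta$ is logarithmic along $D$, with real residues $\alpha_j$, some of which may vanish.

There is an ample divisor $A=\sum e_jD_j$ with all $e_j\geq1$. Indeed, this is true on $\C P^2$. After a blow-up $\pi$ with exceptional curve $E$, one replaces $A$ by $k\pi^*A-E$ with $k$ large.

For a regular $2$-form $\Omega$ on $U$ we put
$$J_\Omega(t)=\oint_{\gamma(t)}\Omega/\eta,$$
where $\Omega/\eta$ is the Gelfand--Leray form. This function is analytic on $I$. For a regular $1$-form $\omega$ we have
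\begin{equation}\label{GL}
\oint_{\gamma(t)}\omega=J_{\eta\wedge\omega},\qquad J_{d\omega}=\theta J_{\eta\wedge\omega}.
\end{equation}

\subsection{A class of multivalued functions}

A \emph{path of class $k$} is a polygonal path with at most $k$ sides and length at most $k$.

\begin{definition}\label{class}
A holomorphic germ $f$ at $t_0\in\C$ belongs to the class $\cC$ if there exist $T>0$ and finite sets $\Sigma_1\subset\Sigma_2\subset\cdots\subset\{|\re t|<T\}\setminus\{t_0\}$ such that:
\begin{enumerate}
\item The germ $f$ can be continued along every path of class $k$ which starts at $t_0$ and avoids $\Sigma_k$. The resulting germs are the \emph{branches} of $f$.
\item If a path of class $k$ from $t_0$ meets $\Sigma_k$ only at its endpoint $c$, then the continuation of $f$ has, near $c$ and for some $N$ and $\nu_0$, a convergent expansion
\begin{equation}\label{exp}
\sum_{\nu\in\frac1N\Z,\ \nu\geq\nu_0}\big(a_\nu+b_\nu\log(t-c)\big)(t-c)^\nu .
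\end{equation}
\item A branch at a point of one of the half-planes $\pm\re t>T$ extends to this half-plane. There it is $O(e^{\kappa|t|})$ for some $\kappa$, and it is killed by some variation operator.
\end{enumerate}
\end{definition}

The set $\Sigma=\bigcup\Sigma_k$ is countable, so a path can be made to avoid it by a small move of its vertices. Hence, up to a small move of the base point, $\cC$ is closed under linear combinations, derivation, imaginary translations and passage to a branch. A branch of a vector of functions is obtained by continuing all its components along the same path.

\begin{theorem}\label{thcont}
The germ of $J_\Omega$ belongs to $\cC$ at every point of $I$ outside a countable set.
\end{theorem}

\subsection{Combinations of derivatives}

For $f_1,\dots,f_m\in\cC$, let
$$W_n=W_n(f_1,\dots,f_m)=\operatorname{span}_\C\{\theta^kf_j\mid 0\leq k\leq n,\ 1\leq j\leq m\}.$$

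\begin{theorem}\label{thgrowth}
Let $K$ and $K'$ be closed discs, each carrying a branch of $(f_1,\dots,f_m)$ which is holomorphic near it. Then the corresponding branches of every $g\in W_n$ satisfy
$$\max_{K'}|g|\leq C^n\max_K|g|.$$
\end{theorem}

\begin{theorem}\label{throots}
Suppose that $f_1,\dots,f_m\in\cC$ are analytic on a real open interval $I$ containing the base point. If $g\in W_n$ is nonzero and real on $I$, then $Z(g,I)\leq Cn$, and the order of $g$ at each end of $I$ is at most $Cn$.
\end{theorem}

\section{Applications to Darboux integrable systems}

\subsection{Reduction of the order of the poles}

\begin{lemma}\label{red}
There exist $f_1,\dots,f_m\in\cC$, analytic on $I$, with the following property. For each $n$ there is a product $\mathcal L$ of $q\leq Cn$ operators $\alpha_j\theta+\mu$, where the $\mu$ are integers with $1\leq\mu\leq Cn$, such that
$$\mathcal L\oint_{\gamma(t)}\omega\in W_q(f_1,\dots,f_m)$$
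for all forms $\omega$ of degree at most $n$.
\end{lemma}

\begin{proof}
For an effective divisor $E$ supported on $D$, let $\mathcal F^p(E)=\Omega_S^p(\log D)\otimes\mathcal O(E)$. By Serre's vanishing theorem, there is $k_0$ such that $H^1(S,\mathcal F^1(kA+E'))=0$ for all $k\geq k_0$ and $0\leq E'\leq A$. Choose a chain $k_0A=E_0<E_1<\cdots$ which adds one component at each step and passes through all the $kA$, $k\geq k_0$. Let $V_i$ be the space of the functions $J_\Omega$ with $\Omega\in H^0(\mathcal F^2(E_i))$.

Suppose that $E_{i+1}=E_i+D_j$, and let $\mu$ be the multiplicity of $D_j$ in $E_{i+1}$. Take $\Omega\in H^0(\mathcal F^2(E_{i+1}))$. In local coordinates adapted to $D$, with $D_j=\{z=0\}$, write $\Omega=z^{-\mu}u(z,w)\frac{dz}z\wedge dw$. As a section of the logarithmic tangent bundle restricted to $D_j$, the field $z\partial_z$ does not depend on the coordinates. Its contraction with $\Omega$, namely $z^{-\mu}u(0,w)\,dw$, is therefore a global section of $\mathcal F^1(E_{i+1})/\mathcal F^1(E_i)$. Since $H^1(\mathcal F^1(E_i))=0$, it lifts to some $\beta\in H^0(\mathcal F^1(E_{i+1}))$. The local expression gives
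$$d\beta=-\mu\,\Omega+\Omega',\qquad \eta\wedge\beta=\alpha_j\Omega+\Omega'',\qquad \Omega',\Omega''\in H^0(\mathcal F^2(E_i)).$$
By \eqref{GL}, $(\alpha_j\theta+\mu)J_\Omega=J_{\Omega'}-\theta J_{\Omega''}$. Hence
$$(\alpha_j\theta+\mu)V_{i+1}\subset V_i+\theta V_i .$$

If $\omega$ has degree at most $n$, then $\eta\wedge\omega$ has poles of order at most $Cn$ along $D$. So $\oint\omega\in V_q$ for some $q\leq Cn$ depending only on $n$. We apply the $q$ operators above, and take for $f_1,\dots,f_m$ a basis of $V_0$. These functions belong to $\cC$ by Theorem \ref{thcont}.
\end{proof}

\subsection{Zeros of pseudo-Abelian integrals}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $g=\mathcal Lf\in W_q$. This function is real on $I$.

\medskip\noindent{\bf The number of zeros.}
For $\alpha\neq0$ we have $(\alpha\theta+\mu)u=\alpha e^{-\mu t/\alpha}\theta(e^{\mu t/\alpha}u)$. By Rolle's theorem, $Z(u,I)\leq Z((\alpha\theta+\mu)u,I)+1$ for every real analytic $u$, including when the right-hand function vanishes identically. Hence Theorem \ref{throots} gives
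$$Z(f,I)\leq q+Z(g,I)\leq Cn.$$

\medskip\noindent{\bf The order at an end.}
By Lemma \ref{ends} below, $\theta$ lowers the order of a function of $\cC$ by at most one. If $g\not\equiv0$, the order of $f$ is thus at most $q$ plus the order of $g$, and Theorem \ref{throots} applies. If $g\equiv0$, then $f$ is a nonzero solution of an equation with constant coefficients. This equation has order at most $q$, and its characteristic roots are real and of size at most $Cn$. The bound follows again.
\end{proof}

\begin{remark}
The order of growth is optimal. Suppose that the ovals shrink to a nondegenerate extremum of $\log H$ at the origin, with critical value $c$. The integral of $(x^2+y^2)^j(x\,dy-y\,dx)$ is equivalent to a nonzero multiple of $|t-c|^{j+1}$. So a suitable combination of degree at most $n$ has at least $\lfloor (n-1)/2\rfloor$ zeros.
\end{remark}

\subsection{Limit cycles born from a period annulus}

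\begin{proof}[Proof of Theorem \ref{main2}]
For a vector field $X$, let $\omega_X$ be its contraction with $dx\wedge dy$. We have $\omega_{X_0}=R\eta$ with $R$ rational. We rewrite \eqref{H} so that the $P_i$ are the distinct irreducible real polynomials defining the poles of $\eta$ and the zeros and poles of $R$.

Near an orbit of $\mathcal A$, choose an analytic first integral $h$ without critical points, vanishing on this orbit. Since $\eta$ is closed, $\eta=\psi(h)\,dh$, where $\psi$ is meromorphic with at most a simple pole at $0$. Moreover $R\,\psi(h)$ is a unit. Hence, if some $P_i$ vanishes at a point of the orbit, it vanishes on the whole orbit. So $\mathcal A\cap\{\Pi=0\}$ consists of finitely many orbits, and these cut $\mathcal A$ into finitely many families of ovals.

Up to sign, the Melnikov function relative to $h$ is
$$M(h)=\frac1{\psi(h)}\oint\frac{\omega_Y}{R}.$$
The form $\omega_Y/R$ has degree at most $n+C$. By Theorem \ref{main1}, $M$ has at most $Cn$ zeros on each family of ovals. Near one of the exceptional orbits, either $|t-c|$ is comparable to a positive power of $|h|$, or $t=\alpha\log|h|+O(1)$ with $\alpha\neq0$. The bound for the order at an end then bounds the multiplicity of $M$ at $h=0$ by $Cn$.

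Finally, the displacement map is $\eps(M(h)+O(\eps))$, and it is analytic on compact parts of $\mathcal A$. This gives the statement on limit cycles.
\end{proof}

\subsection{Reversible quadratic systems}

The integrable stratum in \cite{RR} is the family
$$\dot x=-y+Bx^2+\mu y^2,\qquad \dot y=x+xy .$$
The function $(1+y)^{-2B}(x^2+Q(y))$ is a first integral when $(1+y)Q'-2BQ=2(y-\mu y^2)$. This equation has a polynomial solution if $B\notin\{0,\frac12,1\}$, and also if $B=1$ and $\mu=0$. So Theorem \ref{main2} applies to all these systems, whether $B$ is rational or not. For $\mu=0$ and $B>0$, the annuli are those bounded by the graphics $(I^1_{14})$, $(DI_{2b})$, $(I^1_{6b})$ and $(H^3_{13})$ of \cite{RR}.

\section{Appendix I --- Analytic continuation of the integrals}

\subsection{Cycles near a divisor}

The following lemma extends the variation relation of \cite{BM,N} to arbitrary complex cycles. We will use it both at infinity and at finite singular values.

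Let $Z$ be a compact subset of a complex surface, and $B$ a curve defined near $Z$. Let $\zeta=d\tau$ be a closed meromorphic form such that $\re\tau$ is single valued. We assume that each point of $Z$ is the origin of coordinates in which
$$B=\{x=0\},\quad \zeta=\alpha\frac{dx}x,\qquad\text{or}\qquad B=\{xy=0\},\quad \zeta=\alpha\frac{dx}x+\beta\frac{dy}y,$$
with $\alpha>0$ and $\beta\in\R$. A point of the second type is a \emph{corner}. Let $\Omega$ be a meromorphic $2$-form with poles on $B$.

\begin{lemma}\label{near}
There exist a neighborhood $V$ of $Z$ and $T>0$ with the following property. Let $\gamma\subset V\setminus B$ be a loop along which $\tau$ has a constant value $\tau_1$, with $\re\tau_1<-T$. Then the germ $\oint\Omega/\zeta$ defined by $\gamma$ extends to $\re\tau<-T$. It is $O(e^{\kappa|\tau|})$ for some $\kappa$, and it is killed by $\prod(T_\alpha-1)^2$, the product being taken over the positive residues of $\zeta$ near $Z$.
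\end{lemma}

\begin{proof}
Choose finitely many closed coordinate bidiscs as above, so that the concentric open bidiscs of half the radius cover $Z$. We take the corner bidiscs pairwise disjoint. Let $V$ be the union of the half bidiscs. Cut $\gamma$ into arcs, each lying in one half bidisc, consecutive arcs being assigned to different bidiscs.

\medskip\noindent{\bf Motion of the division points.}
Each division point $(x_1,y_1)$ lies in a half bidisc which is not of corner type. In its coordinates we put
$$z(\tau)=\big(x_1e^{(\tau-\tau_1)/\alpha},y_1\big),\qquad \re\tau<-T.$$
This point describes a punctured disc transverse to $B$, whose size tends to zero uniformly as $T\to\infty$. For $T$ large, the disc lies in the bidiscs of both adjacent arcs, at a positive distance from the corners.

If $\gamma$ lies in a single half bidisc, we choose one division point on it. In the corner case, we first attach to $\gamma$ a path in its leaf, described back and forth, which leads to a point where $|y|$ is half the radius. We take this point as the division point and move it by the same formula.

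\medskip\noindent{\bf The integral along an arc.}
On the universal cover of a bidisc minus $B$, we use the coordinates $(\log x,y)$, or $(\log x,\log y)$ at a corner. The cover is convex, and the leaves are its intersections with the complex lines $\tau=\mathrm{const}$. Lift an arc, and let $z_0(\tau)$ and $z_1(\tau)$ be the lifted motions of its endpoints. The integral $u(\tau)$ of $\Omega/\zeta$ along the segment $[z_0(\tau),z_1(\tau)]$ is holomorphic for $\re\tau<-T$. The sum of these integrals over the arcs is the desired continuation. The coordinates of the endpoints are $O(|\tau|)$, and the integrand grows at most exponentially in these coordinates. Hence $u=O(e^{\kappa|\tau|})$.

Each endpoint satisfies $z_j(\tau+2\pi i\alpha_j)=\sigma_jz_j(\tau)$, where $\alpha_j$ is a positive residue and $\sigma_j$ is a deck transformation. Therefore $(T_{\alpha_0}-1)u$ is the integral from $z_1(\tau)$ to $\sigma_0^{-1}z_1(\tau+2\pi i\alpha_0)$. Since $\sigma_0$ and $\sigma_1$ commute, this integral is invariant under $T_{\alpha_1}$. So $(T_{\alpha_1}-1)(T_{\alpha_0}-1)u=0$.
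\end{proof}

\subsection{Proof of Theorem \ref{thcont}}

\noindent{\bf Normal forms for $\eta$.}
We blow up further points of $S$, and still write $D$ for the preimage of $D$. Let $D^\infty\subset D$ be the polar divisor of $\eta$. We claim that the surface can then be covered by finitely many bidiscs in which $D\subset\{xy=0\}$ and either
$$\text{(a)}\quad \eta=\alpha\frac{dx}x+\beta\frac{dy}y,\ \ \alpha\neq0,\qquad\text{or}\qquad \text{(b)}\quad \eta=d(x^py^q),\ \ p\geq1,\ q\geq0 .$$
At a point of $D^\infty$, form (a) is obtained by multiplying $x$ by a unit. At any other point, $\eta=dh$ with $h$ holomorphic and vanishing at the point. Form (b) holds as soon as $\{h=0\}\cup D$ has normal crossings. The points where this fails are isolated and stay away from $D^\infty$. So there are finitely many, and the resolution of plane curves removes them.

Let $Y$ be the smallest covering of $S\setminus D^\infty$ on which $\eta$ has a primitive $t$. The ovals lift to $Y$, and we normalize the primitive so that it equals $\log H$ on these lifts. Since the exponents are real, $\re t$ descends to $S\setminus D^\infty$. In each lift of a chart (b) we have $t=c+x^py^q$. The constants $c$ form a countable set with bounded real parts. We choose $t_0\in I$ outside this set.

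\medskip\noindent{\bf Transport of the cycle.}
In a chart (a), let $\xi=x\partial_x/\alpha$. In a chart (b), let
$$\xi=\frac{x\partial_x}{p\,x^p}\quad\text{if } q=0,\qquad
\xi=\frac{|y|^2x\partial_x+|x|^2y\partial_y}{(p|y|^2+q|x|^2)\,x^py^q}\quad\text{if }q\geq1 .$$
We glue these fields by a partition of unity on $S$ and lift the result to $Y$. Where it is defined, the field $\xi$ is smooth, tangent to $D$, and satisfies $\eta(\xi)=1$. Its flow lifts paths in the $t$-plane. We use it to transport $\gamma(t_0)$.

A Hermitian metric on $TS(-\log D^\infty)$ induces a complete metric on $Y$. The fields of the charts (a) are bounded for this metric. Those of the charts (b) have norm $O(|t-c|^{-1+1/N})$, where $N=\max(p+q)$. A ball of radius $1$ in $Y$ meets a bounded number of lifts of the supports of the cut-off functions of type (b). The integral of $|t-c|^{-1+1/N}$ along any segment of length $\ell$ is $O(\ell^{1/N})$. Hence there is $\ell_0>0$ such that no point moves by more than $1$ when $t$ describes a segment of length at most $\ell_0$.

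It follows that, along all paths of class $k$, the cycle stays in a fixed compact set $K_k\subset Y$ for as long as its transport is defined. Let $\Sigma_k$ be the finite set of constants $c$ of the lifted charts whose supports meet $K_k$. If the path avoids $\Sigma_k$, the transport is defined up to the end of the path. The cycle then avoids $D$ and the zeros of $\eta$. This gives property 1 of Definition \ref{class}.

\medskip\noindent{\bf Finite singular values.}
If the path ends at $c\in\Sigma_k$, the cycles approach the compact set $Z=K_k\cap t^{-1}(c)$. We apply Lemma \ref{near} on $Y$ to $\tau=\log(t-c)$, to $B=t^{-1}(c)\cup D$ and to the form $\Omega/(t-c)$. The residues are integers, so the integral is killed by $(T_N-1)^2$, in the variable $\tau$, for some integer $N$. It can thus be written $u_0+\tau u_1$, with $u_0$ and $u_1$ of period $2\pi iN$ and of exponential growth. Hence $u_0$ and $u_1$ are meromorphic in $e^{\tau/N}$ at the origin. This is property 2.

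\medskip\noindent{\bf The two half-planes.}
Let $Z\subset S$ be the union of the components of $D$ with positive residue. Outside any neighborhood of $Z$, the function $\re t$ is bounded below. So Lemma \ref{near}, with $\tau=t$ and $B=D$, applies to the projections of all transported cycles with $\re t<-T$, for a fixed $T$. For $\re t>T$ we use $\tau=-t$. This is property 3. \qed

\section{Appendix II --- Singular parts and growth}

Let $F=(F_1,\dots,F_r)$ be a column vector of functions of $\cC$, with a common set $\Sigma$. A \emph{singular branch} $(G,c)$ of $F$ is a continuation $G$ of $F$ to the universal cover of a punctured disc around $c$, as in property 2. We fix an angle $d\in(-\frac\pi2,\frac\pi2)$ such that no line of direction $e^{id}$ contains two points of $\Sigma$.

\subsection{Laplace integrals}

Let $G$ be a branch in one of the half-planes $\pm\re t>T$. The integral of $G(t)e^{-st}$ along a ray of direction $\pm e^{id}$ in this half-plane converges for $s$ in some half-plane. \emph{It extends to a meromorphic function on $\C$.} Indeed, write the variation equation as
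\begin{equation}\label{diff}
\sum_k\eps_kG(t+w_k)=0,\qquad w_k\in i\R,\qquad \Delta(s):=\sum_k\eps_ke^{sw_k}\not\equiv0 .
\end{equation}
Translating the ray by $w_k$ changes the integral by an entire function. Integrating \eqref{diff}, we find that $\Delta(s)$ times the integral is entire.

Treating each infinite end in this way, we define three kinds of integrals of $G(t)e^{-st}dt$. All are vectors over the field $\mathcal M$ of meromorphic functions on $\C$.
\begin{itemize}
\item $B(G,\ell)$ is taken along a whole line $\ell$ of direction $e^{id}$ which avoids $\Sigma$, where $G$ is a branch continued along $\ell$.
\item $L^\pm(G,c)$, for a singular branch, is taken along the loop which comes from infinity along $c\pm e^{id}\R_+$, turns once around $c$, and returns along the same ray.
\end{itemize}

\begin{lemma}\label{span}
The vectors $L^+(G,c)$, the vectors $L^-(G,c)$ and the vectors $B(G,\ell)$ span the same subspace $\mathcal E$ of $\mathcal M^r$.
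\end{lemma}

\begin{proof}
Let $\mathcal E^+$ be the span of the $L^+(G,c)$. Fix a branch $G$ in the left half-plane, and continue it along the lines lying between two given lines $\ell$ and $\ell'$. Inside the strip $|\re t|\leq T$ these continuations use paths of bounded class. So they are obstructed at finitely many points only, and at most once on each line. By Cauchy's theorem, $B(G,\ell')-B(G,\ell)$ is, up to signs, the sum of the integrals $L^+$ at these points. Each $L^+$ is itself such a difference, for two lines close to $c$.

In particular, the class of $B(G,\ell)$ modulo $\mathcal E^+$ does not depend on $\ell$. Choose $\ell$ so that all the lines $\ell+w_k$ avoid $\Sigma$. The relation \eqref{diff} persists under continuation along $\ell$. Integrating it gives
$$\sum_k\eps_ke^{sw_k}B(G,\ell+w_k)=0 .$$
Hence $\Delta(s)B(G,\ell)\in\mathcal E^+$, and $\mathcal E^+$ is the span of the $B(G,\ell)$. The same argument, with the half-planes exchanged, applies to the $L^-(G,c)$.
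\end{proof}

We now recall the asymptotics of the loop integrals. Let $G$ have the expansion \eqref{exp}. We choose $\log(t-c)$ so that its imaginary part on the outgoing ray is $d$ or $d+\pi$. Hankel's formula, applied term by term, associates to $e^{sc}L^\pm(G,c)$ the formal series
\begin{equation}\label{formal}
\widehat G=\sum_\nu\big(a_\nu\chi(\nu)+b_\nu\chi'(\nu)-b_\nu\chi(\nu)\log s\big)s^{-\nu-1},
\qquad \chi(\nu)=-\frac{2\pi i\,e^{-i\pi\nu}}{\Gamma(-\nu)} .
\end{equation}
The zeros of $\chi$ are the nonnegative integers, and they are simple. So \emph{$\widehat G=0$ if and only if $G$ is holomorphic at $c$.}

By property 1, the ray can be rotated slightly without meeting a singularity. Hence, by the classical Borel--Laplace estimates (see \cite{Ba}), $\widehat G$ is the Gevrey asymptotic expansion of $e^{sc}L^\pm(G,c)$ in a sector $\mathcal S^\pm$ of opening larger than $\pi$, bisected by $\pm e^{-id}\R_+$. This means that the remainder after the terms with $\nu<m$ is at most $C^mm!\,|s|^{-m}$, for $m\geq1$ and $|s|$ large. The logarithmic terms are covered by differentiating in $\nu$.

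Such estimates are preserved by sums and products. A function with zero Gevrey expansion is exponentially small, and so vanishes identically in a sector of opening larger than $\pi$ (Watson's lemma). We obtain the following fact, for each of the two signs.
\begin{itemize}
\item[(W)] A nonzero minor formed from vectors $e^{sc}L^\pm(G,c)$ has a nonzero formal expansion. In particular, its modulus lies between two powers of $|s|$ for large $s\in\mathcal S^\pm$.
\end{itemize}

\subsection{The rank theorem}

\begin{theorem}\label{rank}
If $F_1,\dots,F_r\in\cC$ are linearly independent over $\C[\theta]$, then there are singular branches $(G_1,c_1),\dots,(G_r,c_r)$ of $F$ such that $\det(\widehat G_1,\dots,\widehat G_r)\neq0$.
\end{theorem}

\begin{proof}
By (W), it suffices to show that $\mathcal E=\mathcal M^r$.

\medskip\noindent{\bf The space $\mathcal E$ is defined over $\C(s)$.}
Consider the basis of $\mathcal E$ in reduced echelon form. Its entries are meromorphic on $\C$, and they are quotients of minors of any other basis. By Lemma \ref{span}, we can use a basis of vectors $L^+$, and also a basis of vectors $L^-$. By (W), the entries have polynomial growth in $\mathcal S^+$ and in $\mathcal S^-$. These sectors cover a neighborhood of infinity, so the entries are rational.

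\medskip\noindent{\bf A combination without singularities.}
Suppose that $\mathcal E\neq\mathcal M^r$. Then some nonzero polynomial row vector $P(s)$ annihilates $\mathcal E$. Let $u=P(\theta)F$. Integration by parts gives
$$L^+(P(\theta)G,c)=P(s)L^+(G,c)=0$$
for every singular branch. By \eqref{formal}, $P(\theta)G$ is holomorphic at $c$. Thus $u$ can be continued across every boundary point of its disc of convergence, and so $u$ is entire.

By property 3, $u$ is killed by a variation operator and has exponential growth in the two half-planes. It has polynomial growth in the remaining strip. Hence $u$ is of exponential type. Write the variation operator as $(T_\alpha-1)\Delta'$. The function $\Delta'u$ is entire, periodic and of exponential type, so it is a finite combination of functions $e^{kt/\alpha}$. Thus $\Delta'Q_1(\theta)u=0$ for some nonzero polynomial $Q_1$. By induction on the number of factors, $Q(\theta)u=0$ for some nonzero $Q$. This contradicts the independence of the $F_j$.
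\end{proof}

\subsection{Proof of Theorem \ref{thgrowth}}

The $\C[\theta]$-module generated by $f_1,\dots,f_m$ is the direct sum of a free module, with basis $F_1,\dots,F_r\in\cC$, and of a torsion module $\mathcal T$. The latter is a finite dimensional space of exponential polynomials. Each $g\in W_n$ is written uniquely as
$$g=P(\theta)F+e,\qquad P(s)=\sum_{k\leq n+C}p_ks^k,\quad p_k\in\C^r,\quad e\in\mathcal T .$$
We fix a norm on $\mathcal T$, and put
$$\|P\|=\max_k k!\,|p_k|,\qquad \|g\|=\|P\|+|e| .$$
By Cauchy's inequalities, on any fixed closed disc carrying a branch,
\begin{equation}\label{upper}
|g|\leq C^n\|g\| .
\end{equation}
So it suffices to prove that $\|g\|\leq C^n\max_K|g|$. This is clear if $r=0$, and we suppose that $r\geq1$.

\medskip\noindent{\bf An invertible matrix of formal series.}
Let $\K$ be the field of Gevrey series $\sum_{m\geq m_0}u_ms^{-m}$, that is, of those with $|u_m|\leq C^mm!$ for some $C$ and all $m\geq1$. Take the singular branches $(G_i,c_i)$ of Theorem \ref{rank}, and write
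$$\widehat G_i=\sum_{j=0}^{N-1}\sum_{l=0}^1s^{-j/N}(\log s)^l\,\varphi_{ijl},\qquad \varphi_{ijl}\in\K^r .$$
The $\varphi_{ijl}$ span $\K^r$, since otherwise the determinant of the $\widehat G_i$ would vanish. We choose $r$ of them as the columns of an invertible matrix $\Phi$, and write $\Phi^{-1}=\sum_{m\geq-m_0}\Psi_ms^{-m}$, with $m_0\geq0$.

\medskip\noindent{\bf Recovering $P$ from the singular parts of $g$.}
Fix a small circle around each $c_i$. Cover these circles, each described $2N$ times, by finitely many closed discs carrying the determinations of $G_i$. Let $M$ be the maximum of $|g|$ on these discs and on $K$.

Expand the branch of $g$ at $c_i$ as in \eqref{exp}. By Cauchy's formula, $|a_\nu|+|b_\nu|\leq CM$ for all $\nu\leq m_0$. Since $e$ is entire, the series \eqref{formal} of this branch is $P\widehat G_i$. Its terms in $s^{k-j/N}$ correspond to $\nu=-k-1+j/N$, and at this point $|\chi|+|\chi'|\leq C^{|k|+1}/k!$. Here and below, $k!$ means $1$ when $-m_0\leq k<0$. Write $P\Phi=\sum_kv_ks^k$. We obtain
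$$v_k=0\quad\text{for }k>n+C,\qquad |v_k|\leq\frac{C^nM}{k!}\quad\text{for }k\geq-m_0 .$$
Now $P=(P\Phi)\Phi^{-1}$, so $p_k=\sum_mv_{k+m}\Psi_m$. Hence
$$k!\,|p_k|\leq C^nM\sum_{-m_0\leq m\leq n+C}\frac{k!\,m!}{(k+m)!}.$$
Each quotient is at most $1$ for $m\geq0$, and at most $(k+1)^{m_0}$ for $m<0$. Therefore $\|P\|\leq C^nM$. Restricting $e=g-P(\theta)F$ to $K$, we also get $|e|\leq C^nM$. So
\begin{equation}\label{lower}
\|g\|\leq C^nM .
\end{equation}

\medskip\noindent{\bf Propagation to $K$.}
Each of the finitely many discs is joined to $K$ by a fixed chain of discs along which $F$ is continued. The bound \eqref{upper} holds near these chains. By the two constants theorem, there is $\vartheta\in(0,1)$, independent of $n$ and $g$, such that
$$M\leq\big(\max_K|g|\big)^{\vartheta}\big(C^n\|g\|\big)^{1-\vartheta}.$$
Together with \eqref{lower}, this yields $\|g\|\leq C^n\max_K|g|$. \qed

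\section{Appendix III --- Counting the zeros}

\subsection{Functions near an end of the interval}

Near an end of $I$ we use a variable $\tau$ which tends to $-\infty$. It is defined by $t=c\pm e^\tau$ at a finite end, and by $t=\pm\tau$ at an infinite end. The order of $u$ is then the supremum of the $\lambda$ such that $u=O(e^{\lambda\tau})$. From now on, the operators $T_\alpha$ act in the variable $\tau$.

\begin{lemma}\label{ends}
Let $u\in\cC$ be analytic on $I$. Then $u$ extends to a half-plane $\re\tau\leq\tau_0$, where it has exponential growth and is killed by a variation operator. At a finite end this operator can be taken as $(T_N-1)^2$, with $N$ an even integer.

If $\lambda$ is less than the order of $u$, then $u=O(e^{\lambda\re\tau})$ on each horizontal half-strip. In particular, $\theta$ lowers the order by at most one.
\end{lemma}

\begin{proof}
The restriction of $u$ near the end is reached by a path of bounded class running close to $I$. So the first part follows from properties 2 and 3.

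Suppose that $u=O(e^{\lambda'\tau})$ on the real axis, with $\lambda'>\lambda$. On the line $\re\tau=\tau_0$ the function $u$ has polynomial growth. For $k$ large, $u\,e^{-\lambda'\tau}(\tau-\tau_0-1)^{-k}$ is thus bounded on the boundaries of the two quadrants which form the half-plane. It is bounded in these quadrants by the Phragm\'en--Lindel\"of principle. This gives the estimate on half-strips, and the last assertion follows from Cauchy's inequalities.
\end{proof}

For $\alpha>0$ we put
$$\delta_\alpha u(\tau)=\frac{u(\tau+\pi i\alpha)-u(\tau-\pi i\alpha)}{2i}.$$
Up to a translation and a constant factor, this is $T_\alpha-1$. If $u$ is real on the real axis, then $\delta_\alpha u(\tau)=\im u(\tau+\pi i\alpha)$ there. The next lemma is Petrov's argument.

\begin{lemma}\label{petrov}
Let $u\not\equiv0$ be holomorphic near $\{\re\tau\leq\sigma,\ |\im\tau|\leq\pi\alpha\}$, real on the real axis, and $O(e^{\lambda\re\tau})$ for some $\lambda\in\R$. Suppose that $u$ has no zero on the side $\re\tau=\sigma$, and that the increment of its argument along this side is at most $V$. Then
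$$Z(u,(-\infty,\sigma))+\alpha\lambda\leq Z(\delta_\alpha u,(-\infty,\sigma])+\frac V{2\pi}+2 .$$
\end{lemma}

\begin{proof}
We apply the argument principle to the rectangle $\sigma'\leq\re\tau\leq\sigma$, $|\im\tau|\leq\pi\alpha$. Zeros on the horizontal sides are excluded by small indentations, which contribute negatively. On a horizontal side, the argument varies by at most $\pi$ between consecutive zeros of $\delta_\alpha u$, and it is locally constant if $\delta_\alpha u\equiv0$. So the two horizontal sides together contribute at most $2\pi\big(Z(\delta_\alpha u,(-\infty,\sigma])+1\big)$.

By the Cauchy--Riemann equations, the left side contributes $-m'(\sigma')$, where
$$m(\sigma')=\int_{-\pi\alpha}^{\pi\alpha}\log|u(\sigma'+iy)|\,dy\leq2\pi\alpha\lambda\sigma'+\mathrm{const}.$$
The function $m$ is continuous and piecewise smooth. Hence $m'(\sigma')\geq2\pi\alpha\lambda-1$ along some sequence $\sigma'\to-\infty$ for which the left side contains no zero. We add the contributions and pass to the limit.
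\end{proof}

\subsection{Proof of Theorem \ref{throots}}

We use a classical consequence of Jensen's formula and the Borel--Carath\'eodory inequality (see \cite{KY}). Let $K\subset\operatorname{int}K'$ be fixed closed rectangles. Let $u\not\equiv0$ be holomorphic near $K'$, with $\max_{K'}|u|\leq e^{L}\max_K|u|$ and $L\geq1$. Then $u$ has at most $CL$ zeros in $K$, and its argument varies by at most $CL$ along any segment of $K$ which contains no zero.

With Theorem \ref{thgrowth}, this shows that $g$ has at most $Cn$ zeros on any fixed compact subinterval of $I$. It remains to treat an end.

\medskip\noindent{\bf The successive variations.}
By Lemma \ref{ends}, there are $\alpha_1,\dots,\alpha_p>0$ such that $\delta_{\alpha_p}\cdots\delta_{\alpha_1}$ kills $f_1,\dots,f_m$. At a finite end we take $p=2$ and $\alpha_1=\alpha_2=N$, with $N$ even. Put
$$g_0=g,\qquad g_i=\delta_{\alpha_i}g_{i-1}.$$
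At an infinite end, $\delta_{\alpha_i}$ forms a combination of imaginary translates of branches. At a finite end, it forms a combination of two branches at the same point $t$. In both cases it preserves $\cC$ and commutes with $\theta$. Therefore $g_p=0$, and each $g_i$ lies in the space $W_n$ generated by the fixed functions $\delta_{\alpha_i}\cdots\delta_{\alpha_1}f_j\in\cC$. So Theorem \ref{thgrowth} applies to each $g_i$.

Moreover, $g_i=O(e^{-Cn\re\tau})$ on horizontal half-strips, with an implied constant depending on $g$. This follows from property 3 at an infinite end, and from \eqref{exp} at a finite end.

\medskip\noindent{\bf Conclusion.}
Fix $\sigma_0$ so that the $f_j$ are holomorphic near $\re\tau\leq\sigma_0+p+1$, and let $Z_i=Z(g_i,(-\infty,\sigma_0+i])$. If $g_{i-1}\equiv0$, then $Z_{i-1}=0$. Otherwise, we apply Lemma \ref{petrov} to $g_{i-1}$, with $\alpha=\alpha_i$, $\lambda=-Cn$ and a suitable $\sigma\in(\sigma_0+i-1,\sigma_0+i)$. By Theorem \ref{thgrowth}, we can take $V\leq Cn$. Hence
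$$Z_{i-1}\leq Z_i+Cn .$$
Since $Z_p=0$, all the $Z_i$ are at most $Cn$. In particular, $g$ has at most $Cn$ zeros near the end.

Finally, let $\lambda$ be less than the order of $g$. By Lemma \ref{ends}, Lemma \ref{petrov} applies to $g$ with this $\lambda$. It gives $\alpha_1\lambda\leq Z_1+Cn\leq Cn$. \qed

\end{document}
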